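# Real-analytic geodesic flows on the two-sphere with polynomial integrals of every minimal degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ we construct a real-analytic Riemannian metric on $S^2$ whose geodesic flow has a nontrivial polynomial integral of degree $k$ and none of lower degree. For odd $k$ the metric is polynomially superintegrable. We also prove that real-analytic superintegrable metrics with no integral of low degree are dense among the Zoll metrics near the round metric. The same holds throughout the component of the round metric in the space of nonnegatively curved Zoll metrics.

## 1. Introduction

Let $g$ be a Riemannian metric on $S^2$, with Hamiltonian $H=\frac12|p|_g^2$. A *polynomial integral* is a smooth first integral of the geodesic flow that is a homogeneous polynomial in the momenta. It is *trivial* if it is a constant multiple of a power of $H$. Let $d(g)\in\mathbb N\cup\{\infty\}$ be the least degree of a nontrivial polynomial integral.

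The metric is *superintegrable* if it has two polynomial integrals that, together with $H$, are functionally independent. It is *Zoll* if all its geodesics are closed; they are then simple and of equal length [GG]. The round metric is denoted by $g_0$.

### Previous results

Real-analytic metrics with $d(g)=1$ or $2$ are classical. The values $3$ and $4$ arise from the Goryachev–Chaplygin and Kovalevskaya tops [BKF] and from later families such as [DM].

Bolsinov, Kozlov and Fomenko [BKF] raised the question whether larger finite values occur; see also [BMMT, §3]. Kiyohara [Ki] constructed smooth Zoll metrics with an integral of any given degree. Matveev [Ma] proved that they have no nontrivial integral of lower degree, which settled the question for $C^\infty$ metrics. These metrics have constant curvature on an open set, so they are not real-analytic. By [Ma], they are not superintegrable either.

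Superintegrable metrics on $S^2$ with a cubic integral were found by Matveev and Shevchishin [MS], and with an integral of any odd degree by Valent [Va]. For recent work see [DMPS] and [BKM, §8.2]. All these metrics are rotationally symmetric, so they have $d(g)=1$.

To my knowledge, no real-analytic metric on $S^2$ with $5\le d(g)<\infty$ was known, and no superintegrable metric on $S^2$ with $d(g)>1$.

### New results

**Theorem A.** *For every $k\ge3$ there are real-analytic Zoll metrics $g$ on $S^2$, arbitrarily $C^\infty$-close to $g_0$, with $d(g)=k$. The integral of degree $k$ is real-analytic.*

**Theorem B.** *For every odd $m\ge3$ there are real-analytic superintegrable Zoll metrics $g$ on $S^2$, arbitrarily $C^\infty$-close to $g_0$, with $d(g)=m$. They have real-analytic integrals $I_1,I_2,I_3$ of degrees $2m-1,\ 2m-1,\ m$ satisfying*
$$I_1^2+I_2^2+(2H)^{m-1}I_3^2=(2H)^{2m-1}.$$

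**Theorem C.** *Let $g$ be a smooth Zoll metric on $S^2$. Suppose that $g$ is sufficiently $C^\infty$-close to $g_0$, or that it lies in the connected component of $g_0$ in the space of Zoll metrics with curvature $K\ge0$. Then, for every $k$, the metric $g$ is a $C^\infty$-limit of real-analytic superintegrable Zoll metrics $g_j$ with $d(g_j)>k$.*

The problem list [BMMT, §3.2] asks for a superintegrable system on $S^2$ with no nontrivial integral of degree one or two. It asks this for systems with a nonconstant potential, which we do not treat. Theorem B solves the corresponding problem for geodesic flows.

### Method

One motivation for seeking algebraic examples is the work of Honda and Nakata [HN]. They obtain non-standard real-analytic Zoll Einstein–Weyl spaces from a simple compact algebraic surface by allowing the twistor lines to be singular real rational curves. The halves of these curves are discs with boundary on a real sphere.

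A similar picture appears for our superintegrable Zoll surfaces. Our twistor lines are real rational curves of high degree on a quadric, and the affine coordinates of the quadric become polynomial integrals. We use a polynomial symplectic automorphism of the affine quadric that turns one half of each curve into a holomorphic disc of the kind studied by LeBrun and Mason [LM1, LM2]. Computing $d(g)$ then becomes an algebraic problem, and density follows by the Andersén–Lempert method [AL, FR].

Lemma 1 and Proposition 3 below are versions of the LeBrun–Mason construction, phrased in terms of fibrewise holomorphic first integrals as in [BLP, BP]. We prove them in the form needed.

## 2. Twistor maps

### Notation

The dot denotes the complex bilinear product on $\mathbb C^3$. Put
$$Y=\{q=(x,y,z)\in\mathbb C^3: q\cdot q=1\},\qquad \Omega_q(a,b)=\det(q,a,b).$$
Then $\Omega$ is a holomorphic symplectic form on $Y$, and $q\mapsto-q$ changes its sign. The real locus of $Y$ is $S^2$.

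The degree of $R\in\mathbb C[Y]$ is the least degree of a polynomial representing it. The top homogeneous part of such a representative, restricted to the null cone $q\cdot q=0$, is the *leading form* of $R$. It is nonzero if $R\ne0$.

Let $\Sigma$ be the set of vectors $v=\frac12(e_1+ie_2)$ with $e_1,e_2\in\mathbb R^3$ orthonormal. These are the null vectors with $|v|^2=\frac12$. Put $n=e_1\times e_2$. The correspondence $n\leftrightarrow[v]$ identifies $S^2$ with the conic $Q\subset\mathbb{CP}^2$ of null lines.

The circle acts on $\Sigma$ by $\rho_tv=e^{-it}v$, with generator $V$. A function $U$ on $\Sigma$ has *modes* $U_k$, defined by $U\circ\rho_t=\sum U_ke^{ikt}$. Modes of differential forms are defined in the same way, using $\rho_t^*$.

For $g=\lambda^2g_0$, the map $v\mapsto\lambda\langle e_2,\cdot\rangle\in T_n^*S^2$ identifies $\Sigma$ with the unit cotangent bundle. The Liouville form becomes $\lambda\theta$, where $\theta=e_2\cdot dn$. Its Reeb field $X$ generates the geodesic flow. With $X_\perp=[V,X]$, the standard structure equations are
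$$[V,X_\perp]=-X,\qquad [X,X_\perp]=KV.$$
Hence $X=\eta_++\eta_-$, where $\eta_\pm=\frac12(X\mp iX_\perp)$ shifts modes by $\pm1$.

Homogeneous polynomials of degree $d$ in the momenta correspond, by restriction, to functions on $\Sigma$ with modes in $\{-d,-d+2,\dots,d\}$.

**Definition.** An *admissible sphere* is a smoothly embedded two-sphere $N\subset Y$ such that $N=-N$ and $\Omega|_N$ is real and nowhere zero. Admissible spheres carry the $C^\infty$ topology.

A *twistor map* for $g=\lambda^2g_0$, where $\lambda>0$, is a smooth map $F:\Sigma\to N$ into an admissible sphere such that $F$ has only odd modes $\ge-1$ and $F_{-1}=\lambda v$.

For example, $F=v+\bar v=e_1$ is a twistor map for $g_0$, with $N=S^2$.

**Lemma 1.** *A twistor map satisfies $F^*\Omega=d(\lambda\theta)$ and $XF=0$. It is a submersion onto $N$, and $g$ is Zoll.*

*Proof.* The form $\omega=F^*\Omega$ has odd modes $\ge-3$. Its mode $-3$ vanishes, because $F_{-1}$ and all its derivatives lie in the plane $v^\perp=\operatorname{span}(v,n)$. Since $\omega$ is real, it has only the modes $\pm1$. Thus $L_V^2\omega=-\omega$.

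Put $\alpha=\iota_V\omega=(F\times VF)\cdot dF$. Expanding gives
$$F\times VF=2i\,F_{-1}\times F_1+(\text{modes}\ge2).\tag{1}$$
We have $2F_{-1}\cdot F_1=1$, because $F\cdot F=1$. Also $n\times v=-iv$ and $dF_{-1}\equiv\lambda(n\cdot dv)\,n$ modulo $v$. So the mode $-1$ of $\alpha$ is
$$2i\det(F_{-1},F_1,dF_{-1})=\lambda\,n\cdot dv.\tag{2}$$
Therefore $\alpha=\lambda\,n\cdot de_1$ and $L_V\alpha=\lambda\,n\cdot de_2=-\lambda\theta$. As $\omega$ is closed, $L_V\omega=d\alpha$, and so
$$\omega=-L_V^2\omega=-dL_V\alpha=d(\lambda\theta).$$
This form is nowhere zero and its kernel is spanned by $X$. Hence $F$ is a submersion onto $N$ whose fibres are tangent to $X$. The fibres are compact, so all geodesics are closed. ∎

The next proposition describes all polynomial integrals. Its proof uses the classical fact, going back to Darboux and Birkhoff, that the extreme coefficient of an integral is holomorphic.

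**Proposition 2.** *Let $F:\Sigma\to N$ be a twistor map for $g$.*

1. *If $0\neq R\in\mathbb C[Y]$, the lowest mode of $R\circ F$ is $-\deg R$.*
2. *If $U$ is smooth, $XU=0$, and the modes of $U$ are bounded below, then $U=R\circ F$ for some $R\in\mathbb C[Y]$. In particular, $U=0$ if all its modes are positive.*
3. *$d(g)$ is the least degree of a nonconstant $R\in\mathbb C[Y]$ that is real on $N$, and is $\infty$ if there is no such $R$.*

*Proof.* For 1, the mode $-\deg R$ is the leading form of $R$ evaluated at $\lambda v$, and there are no lower modes.

For 2, let $U_k$ be the lowest nonzero mode of $U$. Then $\eta_-U_k=0$. In the same way $\eta_-(\lambda v)=0$. So $\eta_-$ annihilates the ratios of the components of $v$, and it projects to a nonzero vector of type $(0,1)$ on $Q$.

For $c\in\mathbb C^3$, the function $U_k\,(\lambda\,c\cdot v)^k$ has mode zero and is annihilated by $\eta_-$. It is therefore holomorphic on $\{c\cdot v\ne0\}\subset Q$. Thus $\lambda^kU_k$ is a nonzero holomorphic section of $\mathcal O_{\mathbb{CP}^2}(-k)|_Q$. This forces $k\le0$.

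The conic is projectively normal, so $U_k=R_k(\lambda v)$ for a homogeneous polynomial $R_k$ of degree $-k$. Subtract $R_k\circ F$ from $U$ and repeat. The lowest mode rises at each step and cannot be positive, so the process ends at zero.

For 3, the modes of a real function are symmetric about zero. If $R$ is real on $N$ and has degree $d>0$, then $R\circ F$ has extreme modes $\pm d$. Its part with the parity of $d$ is a nontrivial integral of degree $d$. Conversely, by 1 and 2, a nontrivial integral of degree $d$ equals $R\circ F$ with $R$ nonconstant, real on $N$, and of degree at most $d$. ∎

**Proposition 3.** *Let $F:\Sigma\to N$ be a twistor map. Every admissible sphere $N'$ sufficiently close to $N$ is the image of a twistor map $F'$ for some metric $g'$, with $F'\to F$ and $g'\to g$ in $C^\infty$ as $N'\to N$. If $N'$ is real-analytic, so are $F'$ and $g'$.*

*Proof.* Let $\mathcal L$ be the Hilbert manifold of $H^1$ loops $f:\mathbb R/2\pi\mathbb Z\to Y$ with $f(t+\pi)=-f(t)$. Let $\mathcal LN\subset\mathcal L$ be the submanifold of loops in $N$. Let $\mathcal D\subset\mathcal L$ consist of the loops with Fourier modes $\ge-1$ and $f_{-1}\ne0$.

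The set $\mathcal D$ is a complex submanifold. Indeed, the linearized constraint $\xi\mapsto f\cdot\xi$ maps loops with odd modes $\ge-1$ onto functions with even modes $\ge-2$. To see this, take $\xi=hf$ to obtain any $h$ with even modes $\ge0$, and take $\xi=ce^{-it}$ with $c\cdot f_{-1}\ne0$ to obtain the mode $-2$.

The loops $f_v(t)=F(\rho_tv)$ form a compact embedded three-manifold $\mathcal P\subset\mathcal D\cap\mathcal LN$. We show that the intersection is transverse along $\mathcal P$.

Along $f=f_v$ put $T=VF$ and $B=X_\perp F=2i\eta_+F$. Then:

- $T$ has odd modes $\ge-1$, with $T_{-1}\ne0$;
- $B$ has even modes $\ge0$;
- $T,B$ is a real frame of $f^*TN$, with $\Omega(T,B)=d(\lambda\theta)(V,X_\perp)=1$.

Write $\xi\in T_f\mathcal L$ as $aT+bB$, where $a$ has even modes and $b$ has odd modes. Then $\xi\in T_f\mathcal LN$ exactly when $a$ and $b$ are real.

We claim that $\xi\in T_f\mathcal D$ exactly when $a$ has modes $\ge0$ and $b$ has modes $\ge-1$. This condition is clearly sufficient. Conversely, suppose $\xi$ has modes $\ge-1$. Then so does $b=(f\times T)\cdot\xi$, by (1), and hence so does $aT=\xi-bB$. The modes of $a=\det(f,\xi,B)$ are bounded below and $T_{-1}\ne0$. Hence $a$ has modes $\ge0$.

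Every function of either parity is the sum of a real function and a function with modes $\ge0$, both of that parity. So the two tangent spaces span $T_f\mathcal L$. Their intersection is given by real constants $a$ and by $b=\operatorname{Re}(ce^{it})$ with $c\in\mathbb C$. It has dimension three. Thus the intersection is transverse along $\mathcal P$, and $\mathcal P$ is open in it.

Choose compactly supported diffeomorphisms $\chi$ of $Y$, commuting with $-1$, such that $\chi(N')=N$ and $\chi\to\mathrm{id}$ as $N'\to N$. Apply the implicit function theorem to the condition $\chi\circ f\in\mathcal LN$, for $f\in\mathcal D$. It shows that the part $\mathcal P'$ of $\mathcal D\cap\mathcal LN'$ within a small fixed $H^1$-distance of $\mathcal P$ is a compact manifold that converges smoothly to $\mathcal P$. Translation in $t$ is an $H^1$-isometry, so it preserves $\mathcal P'$.

The coefficient $f_{-1}$ of any $f\in\mathcal D$ is null. Hence $\ell(f)=f_{-1}/(\sqrt2\,|f_{-1}|)$ defines an equivariant real-analytic map $\mathcal D\to\Sigma$. It is a diffeomorphism on $\mathcal P$, and therefore on $\mathcal P'$. Define $F'(v)$ to be the value at $t=0$ of the loop $(\ell|_{\mathcal P'})^{-1}(v)$. By equivariance this loop is $t\mapsto F'(\rho_tv)$. So $F'$ is a twistor map, with conformal factor $\lambda'=\sqrt2\,|F'_{-1}|$, and $F'\to F$.

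If $N'$ is real-analytic, then $\mathcal LN'$ is a real-analytic submanifold. The transverse intersection $\mathcal P'$ is then real-analytic, and so are $F'$ and $\lambda'$. ∎

Let $\Gamma$ be the group of polynomial automorphisms of $Y$ that preserve $\Omega$ and commute with $-1$. It contains $SO(3,\mathbb C)$. For $\psi\in\Gamma$, the sphere $\psi(S^2)$ is admissible and real-analytic.

**Corollary 4.** *If $g$ has a twistor map $F$ with image $\psi(S^2)$ for some $\psi\in\Gamma$, then $g$ is superintegrable.*

*Proof.* The components of $\psi^{-1}$ are odd polynomials that are real on $\psi(S^2)$. So the components of $G=\psi^{-1}\circ F$ are polynomial integrals. Since $G:\Sigma\to S^2$ is a submersion, any two of them are independent almost everywhere on $\Sigma$. ∎

The loops $t\mapsto G(\rho_tv)$ are Laurent polynomials in $e^{it}$. Their complexifications are the real rational curves mentioned in the introduction.

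## 3. Proof of Theorem B

Put $u=x+iy$ and $w=x-iy$. Then $Y=\{uw+z^2=1\}$ and $\Omega=-i\,du\wedge dz/u$. For odd $m\geq1$ and $\varepsilon\in\mathbb C$, define
$$\psi_\varepsilon(u,w,z)=\bigl(u,\ w-2\varepsilon zu^{m-1}-\varepsilon^2u^{2m-1},\ z+\varepsilon u^m\bigr).\tag{3}$$
These maps form a one-parameter subgroup of $\Gamma$. It is the Hamiltonian flow of a constant multiple of $u^m$.

Fix an odd $m\ge3$ and a small $\varepsilon\ne0$, and write $\psi=\psi_\varepsilon$. Apply Proposition 3 to the round twistor map and to $N'=\psi(S^2)$. We obtain a real-analytic Zoll metric $g$ with a real-analytic twistor map $F$, and $g\to g_0$ as $\varepsilon\to0$. By Corollary 4, $g$ is superintegrable.

The polynomials $x\circ\psi^{-1}$, $y\circ\psi^{-1}$, $z\circ\psi^{-1}$ have degrees $2m-1$, $2m-1$, $m$. They give the integrals $I_1,I_2,I_3$. Homogenizing $x^2+y^2+z^2=1$ gives the stated relation.

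It remains to prove $d(g)\ge m$. By Proposition 2, this is the following statement.

**Lemma 5.** *If $P\in\mathbb C[Y]$ is nonconstant and real on $S^2$, then $\deg(P\circ\psi^{-1})\ge m$.*

*Proof.* A basis of $\mathbb C[Y]$ compatible with the degree filtration is given by the monomials $M_{r,j}$ of degree $r$, with $|j|\le r$:
$$M_{r,j}=u^jz^{r-j}\quad(j\ge0),\qquad M_{r,j}=w^{-j}z^{r+j}\quad(j<0).$$
Let $\Lambda$ be the set of pairs $(r,j)$ that occur in $P$. Since $w=\bar u$ on $S^2$ and $P$ is real there, $\Lambda$ is symmetric under $j\mapsto-j$.

Embed $\mathbb C[Y]$ in $\mathbb C[u^{\pm1},z]$ by $w=(1-z^2)/u$, and let $D$ be the degree in $z$. The top term of $M_{r,j}$ in $z$ is $\pm u^jz^{r-j}$. These terms are distinct, so $D(P)=\max_\Lambda(r-j)$. Also $D\le2\deg$ on $\mathbb C[Y]$, and $D$ is unchanged by the substitution $z\mapsto z-\varepsilon u^m$.

Suppose that $\deg(P\circ\psi^{-1})\le m-1$. Then $D(P)\le2m-2$. By symmetry,
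$$0\le r-j\le2m-2\quad\text{and}\quad0\le r+j\le2m-2\qquad\text{for all }(r,j)\in\Lambda.\tag{4}$$
By (3), the leading form of $M_{r,j}\circ\psi^{-1}$ is a nonzero multiple of $u^{\delta(r,j)}$, where
$$\delta(r,j)=mr-(m-1)j=\tfrac12\bigl[(r+j)+(2m-1)(r-j)\bigr].$$
By (4), the numbers $r+j$ and $r-j$ are the digits of $2\delta(r,j)$ in base $2m-1$. So $\delta$ is injective on $\Lambda$. The leading forms therefore cannot cancel, and $\deg(P\circ\psi^{-1})=\max_\Lambda\delta$.

But $\Lambda$ contains a pair with $r\ge1$ and $j\le0$, and for this pair $\delta\ge m$. This is a contradiction. ∎

## 4. Proof of Theorem A

Theorem B covers odd $k$. Let $k\ge4$ be even, and put
$$P=z^2(2+xy^{k-3}),\qquad h=z\sqrt{2+xy^{k-3}}.$$
The function $h$ is holomorphic near $S^2\subset Y$, odd, and real on $S^2$. Its holomorphic Hamiltonian field $Z$ commutes with $-1$ and is real along $S^2$. Let $\Phi_\tau$ be the local flow of $Z$ in complex time.

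For small real $\varepsilon$, the sphere $N_\varepsilon=\Phi_{i\varepsilon}(S^2)$ is admissible and real-analytic. Proposition 3 gives real-analytic Zoll metrics $g_\varepsilon\to g_0$. The flow preserves $P=h^2$, so $P$ is real on $N_\varepsilon$. Hence $g_\varepsilon$ has a nontrivial real-analytic integral of degree $k$.

Suppose that $d(g_\varepsilon)<k$ along a sequence of nonzero $\varepsilon\to0$. By Proposition 2 there are nonconstant polynomials $R_\varepsilon=A_\varepsilon+iB_\varepsilon$ of degree $<k$ that are real on $N_\varepsilon$. Here $A_\varepsilon$ and $B_\varepsilon$ have real coefficients. Add a real constant and rescale so that $A_\varepsilon$ has mean zero on $S^2$ and $\|A_\varepsilon\|+\|B_\varepsilon\|=1$ in the sup norm on $S^2$. Then, uniformly on $S^2$,
$$0=\operatorname{Im}(R_\varepsilon\circ\Phi_{i\varepsilon})=B_\varepsilon+\varepsilon\,ZA_\varepsilon+O(\varepsilon^2).$$
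Thus $B_\varepsilon\to0$, and a subsequence of $A_\varepsilon$ converges to a polynomial $A$ of some degree $e$ with $0<e<k$. Moreover $C=ZA=-\lim B_\varepsilon/\varepsilon$ is a polynomial.

The Poisson bracket $\{P,A\}=\pm\det(q,\nabla P,\nabla A)$ is a polynomial, and it equals $2hC$. So
$$\{P,A\}^2=4PC^2\quad\text{in }\mathbb C[Y].$$
The leading form $\hat P=z^2xy^{k-3}$ has a simple zero on $Q$ at $[0:1:i]$. If $C\ne0$, the leading forms of the two sides would vanish there to orders of different parity. Hence $C=0$ and $\{P,A\}=0$.

Let $\hat A$ be the leading form of $A$. The part of $\{P,A\}=0$ of degree $k+e-1$ says that $d\hat P\wedge d\hat A=0$ on the null cone. Contracting with the Euler field gives $k\hat P\,d\hat A=e\hat A\,d\hat P$. So $\hat A^k$ is a nonzero constant multiple of $\hat P^e$. At the simple zero of $\hat P$ this forces $k\mid e$, contradicting $0<e<k$.

Therefore $d(g_\varepsilon)=k$ for all small $\varepsilon\ne0$. ∎

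## 5. Proof of Theorem C

### 5.1 Cited results

Besides standard complex and symplectic geometry, we use two results.

**LeBrun–Mason** ([LM1]; summarized in the introduction of [LM2]). *Let $g$ be a smooth Zoll metric on $S^2$. Its space of unoriented geodesics embeds in $\mathbb{CP}^2\setminus Q$ as a totally real $\mathbb{RP}^2$. This surface is Lagrangian for the sign-ambiguous form $\operatorname{Im}\Omega$ on $\mathbb{CP}^2\setminus Q=Y/\pm1$.*

*The map sending a tangent line to its geodesic extends to the disc bundle formed by one half of each $\mathbb P(T_nS^2\otimes\mathbb C)$. The extension is holomorphic on the discs, and maps the interior diffeomorphically onto $\mathbb{CP}^2\setminus\mathbb{RP}^2$. Each disc meets $Q$ once, transversally, at its $g$-null direction. This identifies $S^2$ conformally with $Q$.*

**Stability of polynomial convexity** ([Fo, LW]). *A compact, smooth, totally real, polynomially convex submanifold of $\mathbb C^n$ remains polynomially convex under $C^2$-small perturbations.*

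We translate the first result into our notation. Let $g=\lambda^2g_0$ be Zoll. Each boundary circle links $Q$ once, so the preimage of $\mathbb{RP}^2$ in $Y$ is connected. It is an admissible sphere $N_g$.

The natural coordinate on each disc is $\zeta^2$, where $\zeta=e^{it}$ on the boundary. Lifting to $Y$ gives a map $F:\Sigma\to N_g$ with $XF=0$, whose loops extend to odd holomorphic functions of $\zeta$ with a simple pole at $0$. After applying an element of $SO(3,\mathbb C)$, we have $F_{-1}=\mu v$ for some $\mu:S^2\to\mathbb C^*$.

The computation (2) gives $\alpha=2\operatorname{Re}(\mu\,n\cdot dv)$, so $0=\alpha(X)=\operatorname{Im}\mu/\lambda$. Replacing $F$ by $-F$ if necessary, we have $\mu>0$. By Lemma 1, $X$ spans the kernel of $d(\mu\theta)$. Thus $d(\mu/\lambda)$ vanishes on the contact distribution, and $\mu/\lambda$ is a constant $c_g>0$.

So $c_g^2g$ has a twistor map $F_g$ with image $N_g$. By Proposition 2, $F_g/c_g$ is the only first integral with lowest mode $\lambda v$ and only odd modes. Since $F_g\cdot F_g=1$, both $c_g$ and $F_g$ are determined by $g$. Finally,
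$$E:\Sigma\times(0,\infty)\to Y\setminus N_g,\qquad E(v,s)=\sum_k(F_g)_k(v)\,e^{-ks},\tag{5}$$
is a diffeomorphism.

### 5.2 Continuity and polynomial convexity

**Lemma 6.** *The constant $c_g$, the map $F_g$ and the sphere $N_g$ depend continuously on the Zoll metric $g=\lambda^2g_0$, in the $C^\infty$ topology.*

*Proof.* We first prove a uniform estimate by a wavefront argument; compare [BLP]. For every $r$ there is a constant $C_r$ such that
$$\|U\|_{C^r}\le C_r\sup|U|\tag{6}$$
whenever $U$ is smooth, has modes $\ge-1$, and is invariant under the geodesic flow of a conformal metric sufficiently close to $g$.

Fix $p\in\Sigma$ and a small transversal to $X$ at $p$, with coordinates $\mathbf y\in\mathbb R^2$. Extend $\mathbf y$ along the orbit of $p$ as a multivalued first integral. For $\xi\in\mathbb R^2\setminus\{0\}$, let $J(s)$ be the value of $\xi\cdot V\mathbf y$ at time $s$ on this orbit.

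By the structure equations, $J$ is a nonzero solution of $J''+KJ=0$, and every nonzero solution arises in this way. All solutions are periodic, because the flow is periodic. If $J$ had no zero, $J\int J^{-2}$ would be a nonperiodic solution. So $J$ has a simple zero, and $J(s_0)<0$ for some $s_0$.

Use $(\mathbf y,s)$ as flow-box coordinates near the point of the orbit at time $s_0$. In this box $U=U(\mathbf y)$, and $\xi\cdot V\mathbf y\le-c|\xi|$ for all $\xi$ in a conic neighbourhood of the given direction. Take cutoffs $\chi(\mathbf y)$ and $\beta(s)$ of small support, with $\int\beta=1$. Rewrite the integral defining $\widehat{\chi U}$ in bundle coordinates $(n,t)$, where $V=\partial_t$:
$$\widehat{\chi U}(\xi)=\int\chi\beta\,Ue^{-i\xi\cdot\mathbf y}\,d\mathbf y\,ds=\sum_{k\ge-1}\int U_k(n)\int a(n,t)\,e^{i(kt-\xi\cdot\mathbf y)}\,dt\,dn.$$
Here $a$ is smooth with compact support, and $|U_k|\le\sup|U|$.

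For large $\xi$ in the cone, the $t$-derivative of the phase is at least $c'(|k|+|\xi|)$. Its higher $t$-derivatives are $O(|\xi|)$. Integrating by parts and summing over $k$ gives
$$|\widehat{\chi U}(\xi)|\le C'_L\,(1+|\xi|)^{-L}\sup|U|\qquad\text{for every }L.$$
Finitely many cones cover all directions, and one $\chi$ serves for all of them. This bounds the derivatives of $U$ near $p$. Finitely many such neighbourhoods cover $\Sigma$. The flow boxes depend continuously on the metric, so the constants are locally uniform. This proves (6).

Now let $g_j=\lambda_j^2g_0\to g$ be Zoll metrics, and put $U^j=F_{g_j}/c_{g_j}$. Then $U^j_{-1}=\lambda_jv$.

Suppose $\sup|U^j|\to\infty$ along a subsequence. By (6), the maps $U^j/\sup|U^j|$ subconverge smoothly to a nonzero first integral of $g$ with only positive modes. This contradicts Proposition 2. So $U^j$ is bounded. By (6) and uniqueness, $U^j\to F_g/c_g$ smoothly.

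Since $U^j\cdot U^j=c_{g_j}^{-2}$, we get $c_{g_j}\to c_g$ and $F_{g_j}\to F_g$. These maps are submersions onto their images. So the nearest-point projection $N_{g_j}\to N_g$ is a local diffeomorphism for large $j$, hence a diffeomorphism. It follows that $N_{g_j}\to N_g$ smoothly. ∎

**Lemma 7.** *If $g$ is Zoll with $K\ge0$, then $N_g$ is polynomially convex in $\mathbb C^3$.*

*Proof.* Rescale so that $c_g=1$. Put $\sigma=\lambda\,n\cdot dv$, and let $\nu$ be the Levi-Civita connection form, with $\nu(V)=1$. The area form of $g$ pulls back to $2i\sigma\wedge\bar\sigma$, and the structure equations read
$$d(\lambda\theta)=\nu\wedge(\sigma+\bar\sigma),\qquad d\nu=-2iK\,\sigma\wedge\bar\sigma.$$
By Lemma 1, the map $(v,t)\mapsto F_g(\rho_tv)$ pulls $\Omega$ back to $(\nu+dt)\wedge(e^{-it}\sigma+e^{it}\bar\sigma)$. Both sides extend holomorphically to $\operatorname{Im}t>0$. Setting $t=is$ gives
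$$E^*\Omega=(\nu+i\,ds)\wedge\alpha_s,\qquad\alpha_s=e^s\sigma+e^{-s}\bar\sigma.$$
Use (5) to regard these as forms on $Y\setminus N_g$. The factors of the $(2,0)$-form $\Omega$ have type $(1,0)$. So $\nu+i\,ds=2i\,\partial s$, and
$$2i\,\partial\bar\partial s=-d\nu=\frac{K}{\sinh2s}\;i\,\alpha_s\wedge\bar\alpha_s\ge0.$$
Extend $s$ by zero on $N_g$. It is then a continuous, nonnegative, plurisubharmonic exhaustion of the Stein manifold $Y$, with zero set $N_g$. Hence $N_g$ is holomorphically convex in $Y$. Since $Y$ is a closed complex submanifold of $\mathbb C^3$, the sphere $N_g$ is polynomially convex. ∎

### 5.3 Approximation by polynomial automorphisms

**Lemma 8.** *Every polynomially convex admissible sphere $N$ has an open neighbourhood $\mathcal V$, in the space of admissible spheres, with the following property. For every real-analytic $N_0\in\mathcal V$, the closure of the orbit $\Gamma N_0$ contains $\mathcal V$.*

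*Proof.* Admissible spheres are totally real. They are Lagrangian for the real symplectic form $\operatorname{Im}\Omega$, for which $-1$ is an antisymplectic involution. By the equivariant Weinstein neighbourhood theorem, the admissible spheres near $N$ are the graphs of differentials of small odd functions on $N$. Let $\mathcal V$ correspond to a small convex open neighbourhood of zero. By stability, we may assume that all its members are polynomially convex.

*Step 1: an analytic isotopy.* Let $N_*\in\mathcal V$. The segment from $N_0$ to $N_*$ is generated by an odd, compactly supported Hamiltonian on $(Y,\operatorname{Im}\Omega)$. Approximate this Hamiltonian, in $C^\infty$ on a large compact set, by an odd real polynomial $\kappa$ in $q$ and $\bar q$. Define $W$ by $\operatorname{Im}\Omega(W,\cdot)=d\kappa$.

The flow of $W$ gives a real-analytic isotopy $N_t\in\mathcal V$, $0\le t\le1$, with $N_1$ as close to $N_*$ as we wish. It suffices to approximate $N_1$.

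*Step 2: a holomorphic flow.* The function $\kappa|_{N_t}$ extends to an odd holomorphic function $h_t$ near $N_t$, depending analytically on $t$. Define the holomorphic field $Z_t$ by $\Omega(Z_t,\cdot)=i\,dh_t$. On $TN_t$ we have
$$\operatorname{Im}\Omega(Z_t,\cdot)=\operatorname{Re}dh_t=d\kappa.$$
Since $N_t$ is Lagrangian, $Z_t-W$ is tangent to $N_t$. So the flow of $Z_t$ carries $N_0$ to $N_t$. It exists up to time one on a neighbourhood of $N_0$.

*Step 3: polynomial Hamiltonians.* Each $N_t$ has a basis of compact polynomially convex neighbourhoods in $Y$. Apply the Oka–Weil theorem on finitely many of them, and use a partition of unity in $t$. This approximates $h_t$, uniformly on a fixed neighbourhood of $\{(t,q):q\in N_t\}$, by polynomials $p_t$ of bounded degree that depend smoothly on $t$. Taking odd parts, we may assume that $p_t$ is odd. The time-one Hamiltonian flow of $ip_t$ then approximates that of $Z_t$ uniformly near $N_0$.

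*Step 4: shears.* On $Y$, an odd polynomial is a sum of homogeneous harmonic polynomials of odd degree. These are spanned by the powers $(c\cdot q)^m$, with $c$ null and $m$ odd. The group $SO(3,\mathbb C)$ is transitive on nonzero null vectors. So the Hamiltonian flow of any complex multiple of $(c\cdot q)^m$ is conjugate to a flow of the form (3), and lies in $\Gamma$.

The Hamiltonian field of $ip_t$ is therefore a finite time-dependent combination of complete fields whose flows lie in $\Gamma$. By the Lie–Trotter product formula, its time-one map is a limit of elements of $\Gamma$, uniformly near $N_0$. Cauchy's estimates upgrade the approximations in Steps 3 and 4 to $C^\infty$ approximations on $N_0$. ∎

**Lemma 9.** *For every $k$ there is an open dense set $\mathcal O_k$ of admissible spheres on which no nonconstant polynomial of degree $\le k$ is real.*

*Proof.* Let $f_1,\dots,f_L$ be a basis of the real vector space of functions $\{\operatorname{Im}R:\deg R\le k\}$ on $Y$. Let $\mathcal O_k$ be the set of admissible spheres on which these functions remain linearly independent. This set is open. If $N\in\mathcal O_k$ and a polynomial $R$ of degree $\le k$ is real on $N$, then $\operatorname{Im}R\equiv0$ on $Y$, so $R$ is constant.

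For density, take any admissible $N$. Choose $q_1,\dots,q_L\in N$ such that the points $\pm q_b$ are all distinct. The function $\det(f_a(q_b'))$ is real-analytic and not identically zero on the connected manifold $Y^L$. So it is nonzero for some points $q_b'$ arbitrarily close to the $q_b$.

A $C^\infty$-small odd Hamiltonian on $(Y,\operatorname{Im}\Omega)$, supported near the points $\pm q_b$, moves each $q_b$ to $q_b'$. Its flow carries $N$ into $\mathcal O_k$. ∎

### 5.4 End of the proof

Normalized uniformizing diffeomorphisms depend continuously on the metric in the $C^\infty$ topology [ES]. Each can be approximated by real-analytic diffeomorphisms. So it suffices to treat metrics conformal to $g_0$.

Let $\mathcal Z$ be the space of conformal Zoll metrics with $K\ge0$. Let $\mathcal Z'\subset\mathcal Z$ consist of those $g$ for which $N_g$ lies in the closure of the orbit $\Gamma S^2$. It contains $g_0$, and it is closed by Lemma 6.

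It is also open. Let $g\in\mathcal Z'$. By Lemma 7, the sphere $N_g$ has a neighbourhood $\mathcal V$ as in Lemma 8. This neighbourhood contains a real-analytic sphere $\psi(S^2)$ with $\psi\in\Gamma$. Hence $\Gamma S^2$ is dense in $\mathcal V$. By Lemma 6, all metrics in $\mathcal Z$ near $g$ belong to $\mathcal Z'$.

Thus $\mathcal Z'$ contains every Zoll metric near $g_0$ and the whole component of $g_0$ in $\mathcal Z$.

Let $g\in\mathcal Z'$, with $\mathcal V$ as above. Since $\Gamma S^2$ is dense in $\mathcal V$ and $\mathcal O_k$ is open and dense, there are $\psi_j\in\Gamma$ with $\psi_j(S^2)\in\mathcal O_k$ and $\psi_j(S^2)\to N_g$. Proposition 3 gives real-analytic Zoll metrics converging to $c_g^2g$. They are superintegrable by Corollary 4, and they satisfy $d>k$ by Proposition 2. Dividing them by $c_g^2$ proves Theorem C. ∎
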